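# Every non-amenable sofic group has anti-Pinsker actions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Austin, Bowen and Shriver constructed actions with completely positive sofic entropy and no direct Bernoulli factor, for certain free products of finite cyclic groups and suitable sofic approximations. We construct such actions for every non-amenable sofic group, for all sofic approximations at once, and with any prescribed entropy $h\in(0,\infty]$. For each $h$ there are continuum many non-isomorphic examples. For Rokhlin entropy, the construction works for every non-amenable group that has a free ergodic action of positive entropy. We also give an explicit algebraic example over every non-abelian free group.

## 1. Introduction

Throughout, $\Gamma$ is a countably infinite group. A *system* is a measure-preserving action of $\Gamma$ on a standard probability space. It has the *weak Pinsker property* if, for every $\varepsilon>0$, it is the direct product of a Bernoulli shift and a system of entropy less than $\varepsilon$. Following [ABS], it is *anti-Pinsker* if it has positive entropy but no nontrivial direct Bernoulli factor.

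### Previous results

Austin [A] proved that free ergodic actions of amenable groups have the weak Pinsker property. Bowen [B4] gave a counterexample for free groups of sufficiently large rank.

The strongest negative result I know of is due to Austin, Bowen and Shriver [ABS]. For $\Gamma=(\mathbb Z/k)^{*d}$ with $k>d\ge3$, they showed that a parity-check subshift has no nontrivial direct Bernoulli factor and is not weakly contained in a Bernoulli shift. Along a suitable sofic approximation, it has entropy $(1-d/k)\log2$ and trivial outer Pinsker factor. The last property implies completely positive entropy.

They ask three questions [ABS, §11.1].

1. Are there explicit anti-Pinsker actions of a free group?
2. Do all non-amenable groups admit anti-Pinsker actions?
3. Given a non-amenable group and $h>0$, are there uncountably many non-isomorphic anti-Pinsker actions with completely positive sofic entropy, and with sofic entropy $h$?

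Without the anti-Pinsker requirement, Austin and Burton [AB] found uncountably many actions of completely positive entropy for every sofic group containing $\mathbb Z$.

### New results

Following Seward [S1], let $h_*=h_*(\Gamma)$ be the supremum of the finite Rokhlin entropies of free ergodic actions of $\Gamma$. If $\Gamma$ is sofic, then $h_*=\infty$.

**Theorem 1.** *Let $\Gamma$ be non-amenable and let $0<h\le h_*$. (For sofic $\Gamma$, this allows every $h\in(0,\infty]$.) There are continuum many pairwise non-isomorphic systems $X$ with the following properties.*

* *(a) $X$ is an inverse limit of Bernoulli shifts. It is free and mixing.*
* *(b) $X$ has no nontrivial direct Bernoulli factor.*
* *(c) $X$ has Rokhlin entropy $h$ and trivial outer Rokhlin Pinsker factor.*
* *(d) If $\Gamma$ is sofic, then along every sofic approximation $X$ has sofic entropy $h$ and trivial outer Pinsker factor.*

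This answers Question 3 for every group for which sofic entropy is defined. It also answers Question 2 for free ergodic actions, under a hypothesis that is plainly necessary.

**Corollary 2.** *For Rokhlin entropy, the following are equivalent.*

* *(i) $\Gamma$ has a free ergodic anti-Pinsker action.*
* *(ii) Some free ergodic action of $\Gamma$ fails the weak Pinsker property.*
* *(iii) $\Gamma$ is non-amenable and has a free ergodic action of positive entropy.*

*In particular, a sofic group is amenable if and only if all its free ergodic actions have the weak Pinsker property.*

The systems of Theorem 1 are not constructed as algebraic actions. Unlike the example of [ABS], they are weakly contained in a Bernoulli shift, so they cannot have totally shattered microstate spaces [ABS, §5.1]. The next theorem retains the algebraic structure and the failure of weak containment, and answers Question 1.

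**Theorem 3.** *Let $\Gamma$ be a free group whose basis contains distinct elements $a,b$. Put $k=128$, and put $s_i=b^iab^{-i}$ and $s_{k+i}=a^iba^{-i}$ for $1\le i\le k$. Let $N$ be the group of all $x\in(\mathbb F_{521}^{2k})^\Gamma$ satisfying*
$$\sum_{i=1}^{2k}\Big(i^n\,x_i(g)+(-i)^n\,x_i(gs_i^{-1})\Big)=0\qquad(g\in\Gamma,\ 0\le n<k).\tag{1}$$
*With Haar measure, $N$ has no nontrivial direct Bernoulli factor and is not weakly contained in a Bernoulli shift. Along some sofic approximation it has entropy $k\log521$ and trivial outer Pinsker factor.*

### Method

Non-amenability provides a linear map that amplifies small differences. We feed independent i.i.d. processes, called *sources*, into an infinite cascade of such maps. A change in any source then forces a change of fixed size in the final output. A direct Bernoulli factor would permit arbitrarily small changes, so none can exist. Consecutive stages communicate only through a very sparse random sample, which lets us compute the entropy exactly.

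The linear map is an expander code in the style of Tanner [T] and Sipser–Spielman [SS]. Related maps over non-amenable groups appear in Bartholdi–Kielak [BK]. Playing a gap in distances against continuous resampling is the idea of Gamarnik–Sudan [GS], and a version of it is used in [ABS]. Bowen [B2] used inverse limits of Bernoulli shifts to construct actions of zero entropy.

## 2. Entropy tools

An *observable* is a measurable map from a system to a finite set. For an observable $\alpha$, put $\alpha^g(x)=\alpha(g^{-1}x)$ and $\alpha^K=(\alpha^g)_{g\in K}$. We call $\alpha^\Gamma$ the *process* of $\alpha$, and write $\langle\alpha\rangle$ for the $\sigma$-algebra it generates. An observable on a Bernoulli shift is *single-site* if it depends only on the coordinate at the identity.

We write $H$ for Shannon entropy, $I$ for mutual information, and $H(p)$ for the entropy of $(p,1-p)$. The $\sigma$-algebra of a factor $Y$ is denoted $\mathcal Y$.

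### 2.1 Rokhlin entropy

For invariant $\sigma$-algebras $\mathcal C,\mathcal F$ of an ergodic system, let
$$h^{\rm Rok}(\mathcal C\mid\mathcal F)=\inf\{H(\xi\mid\mathcal F):\ \xi\text{ countable-valued},\ \mathcal C\subseteq\langle\xi\rangle\vee\mathcal F\}.$$
The Rokhlin entropy of the system is the case where $\mathcal C$ is the full $\sigma$-algebra and $\mathcal F$ is trivial. We use four known results.

* **(F1)** [S1, §1] For a finite probability space $C$, we have $h^{\rm Rok}(C^\Gamma)=\min(H(C),h_*)$. If some free ergodic system has positive Rokhlin entropy, then $h^{\rm Rok}([0,1]^\Gamma)=\infty$.
* **(F2)** [S1, §2] For invariant $\sigma$-algebras, $h^{\rm Rok}(\mathcal C\mid\mathcal F)\le h^{\rm Rok}(\mathcal D\mid\mathcal F)+h^{\rm Rok}(\mathcal C\mid\mathcal D\vee\mathcal F)$.
* **(F3)** ([S2, Theorem 1.2] with [AW].) If $Z$ is free and $Y$ is weakly contained in a Bernoulli shift, then $h^{\rm Rok}(Z\times Y\mid\mathcal Y)=h^{\rm Rok}(Z)$.
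* **(F4)** [B3] If $\Gamma$ is non-amenable, every nontrivial Bernoulli shift factors onto every Bernoulli shift.

**Lemma 4.** *Let $Y$ be an ergodic system, possibly trivial, that is weakly contained in a Bernoulli shift. Let $c$ be a single-site observable on a Bernoulli shift $A^\Gamma$. Every observable $\xi$ on $Y\times A^\Gamma$ satisfies*
$$H(\xi)+H(c\mid\langle\xi\rangle\vee\mathcal Y)\ge\min(H(c),h_*).$$

*Proof.* We may assume $c$ is nonconstant. Replacing $A$ by $A\times[0,1]$ changes neither side. The enlarged base is isomorphic to a product $C\times[0,1]$ in which $c$ is the first coordinate.

The system is now $C^\Gamma\times Y'$, where $Y'=Y\times[0,1]^\Gamma$ is weakly contained in a Bernoulli shift. By (F1) and (F3), its Rokhlin entropy relative to $\mathcal Y'$ is $\min(H(c),h_*)$. By (F2), this relative entropy is at most $H(\xi)+H(c\mid\langle\xi\rangle\vee\mathcal Y')$. Finally, $\mathcal Y\subseteq\mathcal Y'$. ∎

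### 2.2 Outer entropies

The outer Rokhlin entropy of an observable $\beta$ is $\mathsf h_R(\beta)=h^{\rm Rok}(\langle\beta\rangle)$, with the infimum taken in the ambient system.

Let $\Sigma=(\sigma_n:\Gamma\to\operatorname{Sym}(V_n))_n$ be a sofic approximation. As in [ABS, §2.2], let $\Omega(\sigma_n,\mathcal O)$ be the set of labelings of $V_n$ whose empirical measure lies in $\mathcal O$. The outer sofic entropy of $\beta$ is
$$\mathsf h_\Sigma(\beta)=\inf_\eta\ \inf_{\mathcal O}\ \limsup_n\frac1{|V_n|}\log\big|\mathrm{pr}_1\,\Omega(\sigma_n,\mathcal O)\big|.$$
Here $\eta$ ranges over observables, $\mathcal O$ ranges over open neighbourhoods of the law of $(\beta,\eta)^\Gamma$, and $\mathrm{pr}_1$ retains the $\beta$-labels. The sofic entropy of the system is $\sup_\beta\mathsf h_\Sigma(\beta)$; see [K] and [ABS, §2.3].

Let $\mathsf h$ denote either $\mathsf h_R$ or $\mathsf h_\Sigma$. The corresponding outer Pinsker factor is trivial exactly when $\mathsf h(\beta)>0$ for every nonconstant $\beta$. Both outer entropies satisfy
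$$\mathsf h(\alpha)\le\mathsf h(\beta)+H(\alpha\mid\langle\beta\rangle).\tag{2}$$

For $\mathsf h_R$, this is (F2). For $\mathsf h_\Sigma$, fix a finite $F\subset\Gamma$, an $\varepsilon>0$, and a pair $(\eta,\mathcal O)$ as in the definition of $\mathsf h_\Sigma(\beta)$. A sufficiently good microstate for $(\alpha,\beta,\eta)$ has its $\beta$-labeling in $\mathrm{pr}_1\Omega(\sigma_n,\mathcal O)$. That labeling determines an $F$-name at each vertex. The joint empirical distribution of the $\alpha$-label and this name is close to the law of $(\alpha,\beta^F)$. By the method of types, each $\beta$-labeling is therefore compatible with at most $\exp(|V_n|(H(\alpha\mid\beta^F)+\varepsilon))$ $\alpha$-labelings, for large $n$. Taking infima gives (2).

The next lemma is a variant of an argument in [S1, §3].

**Lemma 5.** *Let $c,\gamma$ be observables whose processes are i.i.d. and independent of each other, with $\gamma$ nonconstant. Suppose $\mathsf h(c,\gamma)\ge H(c)+H(\gamma)$. Then for all observables $\beta,\xi$ and every nonempty finite $K\subset\Gamma$,*
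$$I\big(c^K;\langle\beta,\gamma,\xi\rangle\big)\le|K|^2\big(\mathsf h(\beta)+H(\xi)\big).$$

*Proof.* Put $\phi=(\beta,\gamma,\xi)$, $\mathcal F=\langle\phi\rangle$ and $J=I(c^K;\mathcal F)$. Let $D(x)$ be $|K|H(c)$ minus the entropy of the conditional law of $c^K$ given $\mathcal F$ at $x$. Then $\int D\,d\mu=J$.

The factor $\langle\gamma\rangle$ is free. In it, join $x$ to $k'k^{-1}x$ for all distinct $k,k'\in K$. This graph has degree less than $|K|^2$, so it has a measurable proper colouring with $|K|^2$ colours [KST]. Some colour class $U\in\langle\gamma\rangle$ satisfies $\int_UD\,d\mu\ge J/|K|^2$. The sets $k^{-1}U$, for $k\in K$, are pairwise disjoint.

Let $\zeta$ equal $c^K$ on $U$, and let $\zeta'$ equal $c$ outside $K^{-1}U$. Give both a dummy value elsewhere. Then $c$ is $\langle\zeta,\zeta'\rangle$-measurable. Since $c$ is independent of $\langle\gamma\rangle$,
$$H(\zeta'\mid\mathcal F)\le H(\zeta'\mid\langle\gamma\rangle)=(1-|K|\mu(U))H(c).$$
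Also $H(\zeta\mid\mathcal F)=|K|\mu(U)H(c)-\int_UD\,d\mu$. Hence (2) gives
$$H(c)+H(\gamma)\le\mathsf h(\zeta,\zeta',\phi)\le\mathsf h(\phi)+H(c)-J/|K|^2.$$
Finally, $\mathsf h(\phi)\le\mathsf h(\beta)+H(\gamma)+H(\xi)$ by (2). ∎

## 3. An expanding linear map

In §§3–6 the group $\Gamma$ is non-amenable, except in the proof of Corollary 2. Let $\lambda$ be its regular representation. By Kesten's criterion, the average of $\lambda$ over some finite symmetric set has norm less than $1$. Taking a high power gives a list $s_1,\dots,s_{4m}\in\Gamma$, with repetitions allowed, such that
$$\Big\|\frac1{4m}\sum_i\lambda(s_i)\Big\|\le\frac18.\tag{3}$$
The same bound holds on the space $L^2_0$ of mean-zero functions on any Bernoulli shift, since that representation embeds in a multiple of $\lambda$.

Fix a prime $q>4m$. Identify $V=\mathbb F_q^m$ with the polynomials over $\mathbb F_q$ of degree less than $m$. Identify $(u,v)\in V^2$ with the polynomial $T^mu(T)+v(T)$, of degree less than $2m$. Put $\mathbf a_i=(1,i,\dots,i^{m-1})\in V$ for $1\le i\le4m$. Any $m$ of these vectors are linearly independent.

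For a $V^2$-valued observable $f$ and a $V$-valued observable $v$, define the $V$-valued observables
$$Lf=\sum_{i=1}^{4m}f^{s_i}(i)\,\mathbf a_i,\qquad Pv=L(0,v).$$
Here $f^{s_i}(i)$ is the value at $i\in\mathbb F_q$ of the random polynomial $f^{s_i}$. Both operations are linear and commute with pullback under factor maps.

Write $\operatorname{wt}(f)=\mu(f\ne0)$, and set $\delta=1/64$.

**Lemma 6.**

* *(i) On a Bernoulli shift, $\operatorname{wt}(f)\le\delta$ implies $\operatorname{wt}(Lf)\ge2\operatorname{wt}(f)$.*
* *(ii) If the process of $v$ is i.i.d. uniform on $V$, then so is the process of $Pv$.*

*Proof.* (i) Let $E=\{f\ne0\}$, and assume $\varepsilon=\mu(E)>0$. Let $R$ be the fraction of indices $i$ with $f^{s_i}(i)\ne0$. A nonzero polynomial of degree less than $2m$ is nonzero at more than half of the $4m$ points. By invariance of $\mu$, it follows that $\int R\ge\varepsilon/2$.

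Since $R\le\frac1{4m}\sum_i1_{s_iE}$, the bound (3) gives
$$\int R^2\le\varepsilon^2+\varepsilon/64\le\varepsilon/32.$$
Let $G=\{0<R\le1/4\}$. Then $\int_GR\ge\varepsilon/2-4\int R^2\ge3\varepsilon/8$. By Cauchy–Schwarz,
$$\mu(G)\ge\frac{(3\varepsilon/8)^2}{\varepsilon/32}>2\varepsilon.$$
On $G$, the sum defining $Lf$ has between $1$ and $m$ nonzero terms, so $Lf\ne0$.

(ii) The formula for $P$ defines a continuous endomorphism of the compact group $V^\Gamma$. It suffices to prove that it is onto. If it is not, some nonzero finitely supported $y:\Gamma\to V$ annihilates its image. Since $\langle y_g,\mathbf a_i\rangle=y_g(i)$, this means that
$$\sum_iy_{gs_i^{-1}}(i)\,\mathbf a_i=0\quad\text{for all }g\in\Gamma.$$

Let $E$ be the support of $y$, and let $R(g)$ be the fraction of nonzero terms in this sum. As in (i), now with counting measure, $\sum R\ge|E|/2$ and $\sum R^2\le|E|/64$. But each $R(g)$ is either $0$ or greater than $1/4$. Therefore $\sum R\le4\sum R^2\le|E|/16$, a contradiction. ∎

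### Resampling

For an observable $f$, let
$$\operatorname{dis}(f)=1-\sum_a\mu(f=a)^2,$$
the probability that two independent copies of $f$ disagree. This quantity is continuous under convergence in measure, and it does not increase when a function is applied to $f$. For vector-valued $f$,
$$2\operatorname{wt}(f)(1-\operatorname{wt}(f))\le\operatorname{dis}(f)\le2\operatorname{wt}(f).\tag{4}$$

Consider the product $Y\times A^\Gamma$ of a system and a Bernoulli shift, with points $(y,x)$. Adjoin an independent copy $x'$ of $x$ and i.i.d. uniform variables $U_g\in[0,1]$. For $\tau\in[0,1]$, let $x_\tau(g)=x'(g)$ if $U_g<\tau$, and let $x_\tau(g)=x(g)$ otherwise. Each map
$$(y,x,x',U)\mapsto(y,x_\tau)$$
is a factor map from $Y\times(A^2\times[0,1])^\Gamma$ onto $Y\times A^\Gamma$.

For an observable $f$, put $f_{[\tau]}=f(y,x_\tau)$ and $d_f(\tau)=\mathbb P(f_{[0]}\ne f_{[\tau]})$. We need three facts.

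* **(R1)** *$d_f$ is continuous and $d_f(0)=0$.* It is a polynomial if $f$ uses only finitely many coordinates of $x$, and in general it is a uniform limit of such polynomials.
* **(R2)** *If $d_f(\tau)=0$ for some $\tau>0$, then $f$ is $\mathcal Y$-measurable.* Resampling $n$ times gives $d_f(1-(1-\tau)^n)=0$, so $d_f(1)=0$.
* **(R3)** *If $Y$ is trivial, then $d_f(\tau)\le d_f(1)=\operatorname{dis}(f)$.* Given $U$ and the coordinates that were not resampled, $f_{[0]}$ and $f_{[\tau]}$ are i.i.d. Apply Jensen's inequality.

For $p>0$, fix an integer $\ell(p)\ge0$ so large that every $V$-valued observable $\xi$ satisfies
$$\operatorname{wt}(\xi)\le2^{-\ell(p)}\delta\quad\Longrightarrow\quad H(\xi)\le\delta^2p^4/2.\tag{5}$$

Part (ii) of the next lemma says that, after enough amplification, an arbitrarily sparse i.i.d. sample detects disagreement. It allows $f$ to depend on the sample.

**Lemma 7.** *Let $W$ be an inverse limit of Bernoulli shifts $W_n$.*

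* *(i) If $f$ is a $V^2$-valued observable on $W$ and $\operatorname{dis}(Lf)\le\delta$, then $\operatorname{dis}(f)\le\frac12\operatorname{dis}(Lf)$.*
* *(ii) Let $z$ be a $\{0,1\}$-valued observable that is single-site on $W_n$ for all large $n$. Suppose its mean $p$ lies in $(0,\frac14]$ and $H(p)\le h_*$. Let $w=P^{\ell(p)}f$, where $f$ is any $V$-valued observable on $W$. If $\operatorname{wt}(zw)<\delta p^2/4$, then $\operatorname{dis}(w)\le\delta$.*

*Proof.* First let $W$ be a Bernoulli shift, so that the resampling space is also a Bernoulli shift. We claim that for $\eta<2\delta$,
$$d_{Lf}\le\eta\text{ on }[0,\tau]\quad\Longrightarrow\quad d_f\le\eta/2\text{ on }[0,\tau].\tag{6}$$
Indeed, Lemma 6(i), applied to $f_{[0]}-f_{[t]}$, gives $d_{Lf}(t)\ge2d_f(t)$ whenever $d_f(t)\le\delta$. So $d_f$ never equals $\delta$ on $[0,\tau]$. By (R1) it stays below $\delta$, and (6) follows.

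Together with (R3), this proves (i) for Bernoulli shifts, under the weaker hypothesis $\operatorname{dis}(Lf)<2\delta$.

For (ii), suppose $\operatorname{dis}(w)>\delta$. Let $\tau$ be the first time at which $d_w(\tau)=\delta$, and put $\xi=f_{[0]}-f_{[\tau]}$. Applying (6) a total of $\ell(p)$ times gives $\operatorname{wt}(\xi)\le2^{-\ell(p)}\delta$. By (5), $H(\xi)\le\delta^2p^4/2$.

By linearity, the event
$$E=\{w_{[0]}\ne w_{[\tau]}\}=\{P^{\ell(p)}\xi\ne0\}$$
belongs to $\langle\xi\rangle$. It has probability $\delta$.

The observable $c=z_{[0]}z_{[\tau]}$ is single-site on the resampling space. Its mean is $(1-\tau)p+\tau p^2\in[p^2,p]$, so $H(c)\le h_*$. Lemma 4 gives $I(c;1_E)\le H(\xi)$. By Pinsker's inequality,
$$\mathbb P(E\cap\{c=1\})\ge\delta p^2-\sqrt{H(\xi)/2}\ge\delta p^2/2.$$
On $E\cap\{c=1\}$, at least one of $(zw)_{[0]}$ and $(zw)_{[\tau]}$ is nonzero. So this event has probability at most $2\operatorname{wt}(zw)<\delta p^2/2$, a contradiction.

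For general $W$, approximate $f$ in measure by observables $f_n$ on $W_n$. The strict inequality $\operatorname{dis}(Lf_n)<2\delta$, respectively $\operatorname{wt}(zP^{\ell(p)}f_n)<\delta p^2/4$, holds for large $n$. The conclusions pass to the limit. ∎

## 4. The construction

Fix $0<h\le h_*$, and put $h_0=\min(h,1)$. Regard $\{0,1\}$ as a set of constant polynomials in $V$.

**Sources.** At each level $j\ge1$ there are three $\{0,1\}$-valued observables $b_j,r_j,z_j$, called *sources*. Their processes are i.i.d. and mutually independent, and each source has mean at most $1/4$. Write $\omega_j=(b_j,r_j,z_j)$ and $\omega_{<j}=(\omega_1,\dots,\omega_{j-1})$, and define $\omega_{\le j}$ similarly.

Give $r_j$ a positive mean with $H(r_j)\le2^{-j}h_0/4$. By (F4), fix an $\langle r_j\rangle$-measurable observable $v_j$ whose process is i.i.d. uniform on $V$. The means $p_j$ of $z_j$ and $\theta_j$ of $b_j$ are chosen below.

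Put $e_1=0$. For $j\ge2$, let $e_j$ be a source of level less than $j$, chosen so that every source equals $e_j$ for infinitely many $j$.

**Bonding maps.** Let $X_j$ be the Bernoulli shift whose coordinate at the identity is $(\omega_{<j},w_j)$, where $w_j$ is uniform on $V$ and independent of $\omega_{<j}$. Given integers $k_j,\ell_j\ge0$, define observables on $X_{j+1}$ by
$$t_j=(z_j,\ z_jw_{j+1}),\qquad u_j=P^{k_j}L(Lt_j,\ e_j),\qquad w_j=P^{\ell_j}L(u_j,\ v_j).\tag{7}$$

Put $y_j=P^{\ell_j+1}v_j$ and $\mathcal G_j=\langle\omega_{<j},t_j\rangle$. By linearity,
$$w_j-y_j\text{ is }\mathcal G_j\text{-measurable}.\tag{8}$$
The process of $y_j$ is i.i.d. uniform by Lemma 6(ii). It is $\langle r_j\rangle$-measurable, hence independent of $\mathcal G_j$. By (8), the process of $w_j$ is also i.i.d. uniform and independent of $\mathcal G_j$. Consequently,
$$\langle\omega_{<j}\rangle,\quad\langle t_j\rangle,\quad\langle w_j\rangle\quad\text{are mutually independent}.\tag{9}$$

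In particular, $(\omega_{<j},w_j)^\Gamma$ is a factor map $X_{j+1}\to X_j$. Let $X$ be the inverse limit. It is mixing because each $X_j$ is mixing, and free because $X_1$ is free. This proves Theorem 1(a). The $\sigma$-algebras $\mathcal X_j$ increase to the full $\sigma$-algebra, and (7) gives
$$\mathcal X_j\subseteq\langle\omega_{\le j},t_j\rangle.\tag{10}$$

**Parameters.** Fix finite sets $F_j\uparrow\Gamma$, and put $\ell_1=0$. Suppose that $p_i,k_i$ have been chosen for $i<j$, and $\ell_i$ for $i\le j$. Make the following choices in order.

1. Choose a finite $E_j\subset\Gamma$ such that $w_1^{F_j},\dots,w_j^{F_j}$ are determined by $w_j^{E_j}$ and $\omega_{<j}^\Gamma$. This is possible because, in (7), $w_i$ involves only finitely many translates of $w_{i+1}$.
2. Choose a nonempty finite $K_j\subset\Gamma$ with
$$H\big(y_j^{E_j}\mid r_j^{K_j}\big)\le1/j.\tag{11}$$
3. Choose $p_j\in(0,\frac14]$ so small that
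$$H(t_j)=H(p_j)+p_j\log|V|\le\min\Big(\frac{2^{-j}h_0}4,\ \frac1{j|K_j|^2}\Big).\tag{12}$$
4. Choose $k_j\ge j$ with $2^{-k_j}<p_j^2/4$, and put $\ell_{j+1}=\ell(p_j)$.

None of these choices involves the means $\theta_j$. We keep the choices fixed from now on.

The number $h'=h-\sum_j(H(r_j)+H(z_j))$ is positive, possibly infinite. Call $\theta\in[0,\frac14]^{\mathbb N}$ *admissible* if $\sum_jH(\theta_j)=h'$. Every sufficiently small positive number is the first term of an admissible sequence. For admissible $\theta$, write $X=X(\theta)$ for the resulting system. Then
$$\sum_jH(\omega_j)=h.\tag{13}$$

## 5. Entropy: proof of Theorem 1(c) and (d)

Let $\mathsf h$ be $\mathsf h_R$, or $\mathsf h_\Sigma$ for an arbitrary sofic approximation $\Sigma$. It is computed in $X$.

**Lemma 8.** *Every finite tuple $c$ of sources satisfies $\mathsf h(c)\ge H(c)$.*

*Proof.* Note that $c$ is single-site on $X_j$ for large $j$.

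For $\mathsf h_R$, let $\xi$ be countable-valued, with $H(\xi)<\infty$ and with $c$ measurable for $\langle\xi\rangle$. Given $\varepsilon>0$, choose a finite coarsening $\xi'$ of $\xi$ and a finite $F$ with $H(c\mid(\xi')^F)<\varepsilon$. Approximating $\xi'$ in measure gives an observable $\xi''$ on some $X_j$, with $j$ large, such that
$$H(\xi'')<H(\xi)+\varepsilon,\qquad H(c\mid\langle\xi''\rangle)<2\varepsilon.$$
Since $H(c)\le h\le h_*$, Lemma 4 gives $H(c)\le H(\xi)+3\varepsilon$.

For $\mathsf h_\Sigma$, fix an observable $\eta$ and an open neighbourhood $\mathcal O$ of the law of $(c,\eta)^\Gamma$. Approximate $\eta$ by a function $\eta'$ of finitely many coordinates of some $X_j$, with $j$ large, so that the law of $(c,\eta')^\Gamma$ lies in $\mathcal O$.

Label $V_n$ independently according to the base measure of $X_j$. The empirical measure converges in probability to the Bernoulli measure [B1, proof of Theorem 8.1]. Applying the local rule $(c,\eta')$ therefore gives an element of $\Omega(\sigma_n,\mathcal O)$ with probability tending to $1$. Its $c$-labels are i.i.d. By the asymptotic equipartition property,
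$$|\mathrm{pr}_1\Omega(\sigma_n,\mathcal O)|\ge\exp\big(|V_n|(H(c)-o(1))\big).\qquad∎$$

**The entropy equals $h$.** Lemma 8 and (13) give the lower bound for both kinds of entropy. For the upper bounds we may assume $h<\infty$.

By (10), for each $n$ the sources together with $(t_j)_{j\ge n}$ generate $X$. Their entropies sum to at most $h+\sum_{j\ge n}H(t_j)<\infty$, so their join is countable modulo null sets. Letting $n\to\infty$ gives $h^{\rm Rok}(X)\le h$.

For sofic entropy, (2) and (10) show that every observable $\beta$ satisfies
$$\mathsf h_\Sigma(\beta)\le H(\omega_{\le j},t_j)+H(\beta\mid\mathcal X_j)\le h+o(1)\qquad(j\to\infty).$$

**The outer Pinsker factor is trivial.** Let $\beta$ be an observable with $\mathsf h(\beta)\le0$. We show that $H(\beta\mid\mathcal G_j)$ tends both to $H(\beta)$ and to $0$. By Lemma 8, we may apply Lemma 5 to any two disjoint tuples of sources, the second of which is nonconstant.

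*First limit.* Apply Lemma 5 with $c=\omega_{\le n}$, $\gamma=r_{n+1}$ and $\xi$ constant. As $n$ and $K$ are arbitrary, $\beta$ is independent of the $\sigma$-algebra generated by all the source processes.

Choose $\mathcal X_j$-measurable observables $\beta_j$ converging to $\beta$ in measure. By (9), $\langle t_j\rangle$ is independent of $\mathcal X_j$, so
$$H(\beta_j\mid\mathcal G_j)=H(\beta_j\mid\langle\omega_{<j}\rangle).$$
Replacing $\beta_j$ by $\beta$ changes each side by at most $H(\beta\mid\beta_j)+H(\beta_j\mid\beta)=o(1)$. Hence $H(\beta\mid\mathcal G_j)\to H(\beta)$.

*Second limit.* For $j\ge2$, apply Lemma 5 with $c=r_j$, $\gamma=\omega_{<j}$, $\xi=t_j$ and $K=K_j$. By (12),
$$I\big(\beta;r_j^{K_j}\mid\mathcal G_j\big)\le I\big(r_j^{K_j};\langle\beta\rangle\vee\mathcal G_j\big)\le1/j.$$
By (8) and (11), $H(w_j^{E_j}\mid r_j^{K_j},\mathcal G_j)\le1/j$. Combining these bounds,
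$$H(\beta\mid\mathcal G_j)\le\frac2j+H\big(\beta\mid w_j^{E_j},\mathcal G_j\big)\le\frac2j+H\big(\beta\mid w_1^{F_j},\dots,w_j^{F_j},\omega_{<j}^\Gamma\big).$$
The $\sigma$-algebras in the last term increase to the full $\sigma$-algebra, so the right side tends to $0$.

Thus $H(\beta)=0$, and $\beta$ is constant. This proves (c) and (d). ∎

## 6. Rigidity and the end of the proof

**Proposition 9.** *Let $\theta,\tilde\theta$ be admissible, let $B$ be a Bernoulli shift (possibly trivial), and let*
$$\Psi:X(\theta)\times B\to X(\tilde\theta)$$
*be a factor map. For an observable $f$ of the construction, write $f$ for its copy on $X(\theta)$ and $\tilde f$ for the pullback under $\Psi$ of its copy on $X(\tilde\theta)$. If $\mu(w_1\ne\tilde w_1)\le\delta/2$, then $c=\tilde c$ almost everywhere for every source $c$.*

*Proof.* The system $X(\theta)\times B$ is the inverse limit of the Bernoulli shifts $X_n\times B$, and $z_j$ is single-site on these for $n>j$. Also $H(p_j)\le h_*$. So Lemma 7 applies.

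Write $\Delta f=f-\tilde f$. By (7) and linearity,
$$\Delta w_j=P^{\ell_j}L(\Delta u_j,\Delta v_j),\qquad\Delta u_j=P^{k_j}L(L\Delta t_j,\Delta e_j).\tag{14}$$
We prove by induction that $\operatorname{dis}(\Delta w_j)\le\delta$ for all $j$. For $j=1$, this follows from (4).

Assume it holds for $j$. Repeated use of Lemma 7(i) in (14) gives first $\operatorname{dis}(\Delta u_j)\le\delta$, and then
$$\operatorname{dis}(\Delta t_j),\ \operatorname{dis}(\Delta e_j)\le2^{-k_j}\delta.$$
Each of $t_j,\tilde t_j,e_j,\tilde e_j$ has weight at most $1/4$, so both differences have weight at most $1/2$. By (4),
$$\operatorname{wt}(\Delta t_j),\ \operatorname{wt}(\Delta e_j)\le2^{-k_j}\delta<\delta p_j^2/4.\tag{15}$$

Wherever $\Delta t_j=0$, we have $z_j=\tilde z_j$ and hence $z_j\Delta w_{j+1}=0$. Therefore $\operatorname{wt}(z_j\Delta w_{j+1})<\delta p_j^2/4$. By (14), $\Delta w_{j+1}$ has the form $P^{\ell(p_j)}f$. Lemma 7(ii) now gives $\operatorname{dis}(\Delta w_{j+1})\le\delta$, completing the induction.

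So (15) holds for all $j$. Every source equals $e_j$ infinitely often, and $k_j\to\infty$. Hence $\operatorname{wt}(\Delta c)=0$ for every source $c$. ∎

**Proof of Theorem 1(b).** Suppose $X\cong Y\times A^\Gamma$ with $A$ nontrivial. Resampling $A^\Gamma$ gives factor maps
$$\Psi_\tau:X\times(A\times[0,1])^\Gamma\to X.$$
By (R1), $d_{w_1}(\tau)\le\delta/2$ for some $\tau>0$. Proposition 9 gives $d_c(\tau)=0$ for every source $c$. By (R2), every source is $\mathcal Y$-measurable. So (10) gives $\mathcal X_j\subseteq\mathcal Y\vee\langle t_j\rangle$.

Let $\alpha$ be a nonconstant single-site observable on $A^\Gamma$. Being a factor of an inverse limit of Bernoulli shifts, $Y$ is ergodic and weakly contained in a Bernoulli shift. Lemma 4 gives
$$0<\min(H(\alpha),h_*)\le H(t_j)+H(\alpha\mid\mathcal X_j).$$
The right side tends to $0$ as $j\to\infty$, a contradiction. ∎

**Continuum many isomorphism classes.** Choose one admissible $\theta$ for each value of $\theta_1$ in a small interval. Suppose uncountably many of the systems $X(\theta)$ are isomorphic, and identify them with a single system. Its measure algebra is separable. So for two distinct parameters $\theta,\tilde\theta$, the observables $w_1,\tilde w_1$ differ on a set of measure at most $\delta/2$.

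Proposition 9 gives $b_1=\tilde b_1$. Hence $\theta_1=\tilde\theta_1$, a contradiction. Each isomorphism class therefore contains only countably many of these systems, so there are continuum many classes. This completes the proof of Theorem 1. ∎

**Proof of Corollary 2.** Clearly (i) implies (ii). Zero-entropy systems have the weak Pinsker property trivially, and free ergodic actions of amenable groups have it by [A]. So (ii) implies (iii).

Assume (iii). If $h_*=0$, then by (F1) the shift $\{0,1\}^\Gamma$ has generators of arbitrarily small entropy. So does its countable power $[0,1]^\Gamma$, which contradicts the second part of (F1). Thus $h_*>0$, and Theorem 1 gives (i). ∎

## 7. The algebraic example: proof of Theorem 3

In this section $k$ and $s_i$ are as in Theorem 3, and $q=521$. Regard $x_i(g)$ as a label on an edge from $g$ to $gs_i$. Each vertex meets $4k$ edges, and (1) imposes $k$ equations on their labels.

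The numbers $\pm1,\dots,\pm2k$ are distinct modulo $q$. By Vandermonde's determinant, the equations at a vertex can be solved uniquely for any $k$ of the labels, given arbitrary values of the other $3k$. In particular, a nonzero solution at a vertex has more than $k$ nonzero labels.

**Step 1: a product isomorphism.** Let $\pi:\Gamma\to\mathbb Z^2$ send $a$ to $(1,0)$, $b$ to $(0,1)$, and the other basis elements to $0$. At each vertex $g$, exactly $k$ edges lie above each of the four lattice edges at $\pi(g)$.

Let $Y$ be the system given by the uniform spanning tree $T$ of $\mathbb Z^2$, with $\Gamma$ acting through $\pi$. It is ergodic, and almost surely both $T$ and its planar dual are one-ended spanning trees [P; LP, Chapter 10]. Orient both trees towards their ends. Call an edge of our graph *free* if its image is not in $T$.

Given arbitrary labels on the free edges, solve the equations at $g$ for the $k$ edges above the tree edge leaving $\pi(g)$. Every vertex of $T$ has finitely many descendants, so this recursion produces a unique element of $N$. Restriction to the free edges is therefore an isomorphism of compact groups, and it preserves Haar measure.

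Each lattice edge outside $T$ is the edge through which the dual tree exits exactly one face. Given $g$, take the exit edge of the face with lower left corner $\pi(g)$. Assign to $g$ the $k$ edges above it that start at

* $g$, if it is the bottom or left edge;
* $gb$, if it is the top edge;
* $ga$, if it is the right edge.

This identifies the free edges equivariantly with $\Gamma\times\{1,\dots,k\}$. We obtain an isomorphism
$$Y\times N\cong Y\times(\mathbb F_q^k)^\Gamma\tag{16}$$
that is the identity on $Y$, where the last factor is a uniform Bernoulli shift.

**Step 2: a gap.** By (16), $L^2_0(N)$ embeds in $L^2(Y)\otimes L^2_0((\mathbb F_q^k)^\Gamma)$. By Fell absorption, it embeds in a multiple of $\lambda$. So does $L^2_0(N\times B)$, for any Bernoulli shift $B$.

Each of the families $\{s_i\}_{i\le k}$ and $\{s_i\}_{i>k}$ freely generates a free group. By Kesten's formula, $M=\frac1{4k}\sum_i(s_i+s_i^{-1})$ satisfies
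$$\|\lambda(M)\|\le\sqrt{2k-1}/k<1/8.$$

Let $f$ be an $\mathbb F_q^{2k}$-valued observable on $B$ or on $N\times B$. Suppose its process violates (1) at the identity with probability at most $\varepsilon$. Let $E$ be the event that some edge at the identity has a nonzero label. If $E$ occurs and the equations there hold, then more than a quarter of the neighbours also meet a nonzero edge. Hence
$$\tfrac14(\mu(E)-\varepsilon)\le\langle M1_E,1_E\rangle\le\mu(E)^2+\tfrac18\mu(E).\tag{17}$$

Let $\chi$ be the coordinate observable of $N$ at the identity. Suppose $N\cong Y'\times A^\Gamma$. Resample $A^\Gamma$, and apply (17) to $\chi_{[0]}-\chi_{[\tau]}$ with $\varepsilon=0$. Then $\mu(E)$ depends continuously on $\tau$, starts at $0$, and avoids $(0,1/8)$. So it vanishes identically. By (R2), the generator $\chi$ is $\mathcal Y'$-measurable, and $A$ is trivial.

Next suppose $N$ is weakly contained in a Bernoulli shift $B$. The observable $\chi$ is uniform on a nonzero subspace, so $\operatorname{dis}(\chi)\ge1/2$. Thus $B$ has an observable $f$ with $\operatorname{dis}(f)>1/16$ and violation probability less than $1/128$. For $f_{[0]}-f_{[\tau]}$ we may take $\varepsilon<1/64$, and by continuity $\mu(E)=1/16$ for some $\tau$. This contradicts (17).

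**Step 3: entropy.** Take a sofic approximation of $\Gamma$ by finite actions. Form the product of its $n$th term with the action on $(\mathbb Z/n)^2$ through $\pi$. This gives a sofic approximation $\Sigma$, with vertex sets $V_n$. Copying a typical tree from $[0,n)^2$ onto the torus gives microstates for $Y$ along $\Sigma$, by the ergodic theorem.

Work in $Z=Y\times N\times\{0,1\}^\Gamma$. Let $c$ be the Bernoulli coordinate in (16), and let $\gamma$ be the coordinate of the last factor. Adding i.i.d. labels to microstates for $Y$ gives microstates for $Z$ with probability tending to $1$ [B1, proof of Theorem 8.1]. As in Lemma 8,
$$\mathsf h_\Sigma(c,\gamma)\ge H(c)+H(\gamma).$$

Let $y$ be a finite generator of $Y$. Given $U\in\langle\gamma\rangle$ of positive measure, let $\xi$ equal $y$ on $U$ and a dummy value elsewhere. The infinite group $\ker\pi$ fixes $y$ and acts ergodically on $\{0,1\}^\Gamma$. So $\mathcal Y\subseteq\langle\xi\rangle$, while $H(\xi)\to0$ as $\mu(U)\to0$.

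Let $\beta$ be an observable on $N$ with $\mathsf h_\Sigma(\beta)\le0$, computed in $Z$. Lemma 5, with $H(\xi)\to0$, shows that $\langle\beta\rangle\vee\mathcal Y$ is independent of $\langle c\rangle$. Since $\beta$ is $\mathcal Y\vee\langle c\rangle$-measurable, it is $\mathcal Y$-measurable. It is also independent of $\mathcal Y$, so it is constant.

Similarly, (2) gives $H(c)+H(\gamma)\le\mathsf h_\Sigma(\chi)+H(\gamma)+H(\xi)$. Hence $\mathsf h_\Sigma(\chi)\ge k\log q$. Outer entropy computed in $N$ is at least outer entropy computed in $Z$. So $N$ has trivial outer Pinsker factor and entropy at least $k\log q$ along $\Sigma$.

For the upper bound, fix a spanning tree of the torus $(\mathbb Z/n)^2$. In the finite graph on $V_n$, there are $k(1+n^{-2})|V_n|$ edges not above this tree. By the recursion of Step 1, an edge labeling is determined by its values on these edges and by the values of the left sides of (1). For a sufficiently good microstate, those left sides vanish at all but $\varepsilon|V_n|$ vertices. Thus
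$$h_\Sigma(N)\le k\log q+H(\varepsilon)+\varepsilon k\log q$$
for every $\varepsilon\in(0,1/2)$. Letting $\varepsilon\to0$ completes the proof. ∎

## References

[A] T. Austin, *Measure concentration and the weak Pinsker property*, Publ. Math. IHÉS 128 (2018).

[AB] T. Austin and P. Burton, *Uniform mixing and completely positive sofic entropy*, J. Anal. Math. 138 (2019).

[ABS] T. Austin, L. Bowen and C. Shriver, *Algebraic dynamical systems from LDPC codes satisfy a strong negation of the weak Pinsker property*, arXiv:2312.17387.

[AW] M. Abért and B. Weiss, *Bernoulli actions are weakly contained in any free action*, Ergodic Theory Dynam. Systems 33 (2013).

[B1] L. Bowen, *Measure conjugacy invariants for actions of countable sofic groups*, J. Amer. Math. Soc. 23 (2010).

[B2] L. Bowen, *Zero entropy is generic*, Entropy 18 (2016).

[B3] L. Bowen, *Finitary random interlacements and the Gaboriau–Lyons problem*, Geom. Funct. Anal. 29 (2019).

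[B4] L. Bowen, *Sofic homological invariants and the Weak Pinsker Property*, Amer. J. Math. 144 (2022); arXiv:1807.08191.

[BK] L. Bartholdi, with an appendix by D. Kielak, *Amenability of groups is characterized by Myhill's Theorem*, J. Eur. Math. Soc. 21 (2019).

[GS] D. Gamarnik and M. Sudan, *Limits of local algorithms over sparse random graphs*, Ann. Probab. 45 (2017).

[K] D. Kerr, *Sofic measure entropy via finite partitions*, Groups Geom. Dyn. 7 (2013).

[KST] A. Kechris, S. Solecki and S. Todorcevic, *Borel chromatic numbers*, Adv. Math. 141 (1999).

[LP] R. Lyons and Y. Peres, *Probability on Trees and Networks*, Cambridge University Press, 2016.

[P] R. Pemantle, *Choosing a spanning tree for the integer lattice uniformly*, Ann. Probab. 19 (1991).

[S1] B. Seward, *Krieger's finite generator theorem for actions of countable groups II*, J. Mod. Dyn. 15 (2019); arXiv:1501.03367.

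[S2] B. Seward, *Weak containment and Rokhlin entropy*, arXiv:1602.06680.

[SS] M. Sipser and D. Spielman, *Expander codes*, IEEE Trans. Inform. Theory 42 (1996).

[T] R. M. Tanner, *A recursive approach to low complexity codes*, IEEE Trans. Inform. Theory 27 (1981).
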